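\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On Liouville theorems and blow-up rates\\ for higher order evolution equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation
$$
\partial_t^k u+\A u=f(|u|),\qquad (x,t)\in\R^n\times\R,
$$
where $k$ is odd and $\A$ is a homogeneous elliptic operator of order $m$ with real constant coefficients. For $\A=(-\Delta)^{m/2}$ and $f(\zeta)=\zeta^\lambda$, $\lambda>1$, we prove that all entire solutions vanish if and only if $(n-m)\lambda<n+m$. In this range every solution obeys a universal pointwise bound, so blow-up is never faster than self-similar. Non-power nonlinearities are also treated. For $m\ge4$, the Liouville theorem holds in the whole subcritical range for all operators $\A$ if and only if $n\le m+2$. In higher dimensions we construct bounded solutions below the Sobolev exponent.
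\end{abstract}

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq}
\partial_t^k u+\A u=f(|u|)\quad\mbox{in } D\subset\R^{n+1},
\end{equation}
where $n\ge1$, the integer $k\ge1$ is odd, $D$ is an open set, and $\A=a(-i\nabla_x)$. The symbol $a$ is a real homogeneous polynomial of even degree $m\ge2$ which is positive outside the origin. A negative symbol is reduced to this case by passing to $-u(x,-t)$. If $n>m$, then $E$ stands for the fundamental solution of $\A$ whose Fourier transform is $1/a$. It is even, smooth outside the origin, and homogeneous of degree $m-n$.

A solution of~\eqref{eq} is a locally bounded function satisfying the equation in the sense of distributions. It is called entire if $D=\R^{n+1}$ and trivial if it vanishes identically. No sign, growth, initial, or boundary conditions are imposed.

We put $\varkappa=m/k$, $N=n+\varkappa$, and
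$$
\lambda_S=\frac{n+m}{n-m}\ \mbox{ if } n>m,\qquad \lambda_S=\infty\ \mbox{ if } n\le m.
$$
Open balls in $\R^n$ are denoted by $B_r(x)$. For $z=(x,t)$, let
$$
Q_r(z)=B_r(x)\times(t-r^\varkappa,t+r^\varkappa),\qquad d(z)=\sup\{r:Q_r(z)\subset D\}.
$$
The center is omitted when it is the origin. Given $1<\lambda_1\le\lambda_2<\infty$, the class $\F(\lambda_1,\lambda_2)$ consists of the functions $f$ on $[0,\infty)$ such that $f(0)=0$, $f>0$ elsewhere, $f(\zeta)/\zeta^{\lambda_1}$ is non-decreasing, and $f(\zeta)/\zeta^{\lambda_2}$ is non-increasing.

Kon'kov and Shishkov~\cite{KS} studied the inequality corresponding to~\eqref{eq}, for a much larger class of operators, in the half-space $t>0$ under the condition $\partial_t^{k-1}u(x,0)\ge0$. They found a Dini-type condition on $f$ which forces $u=0$. For $f(\zeta)=\zeta^\lambda$ and $N>m$ their assumptions become $1<\lambda\le N/(N-m)$. If $k=1$, this is the Fujita range
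\begin{equation}\label{fujita}
1<\lambda\le1+\frac mn,
\end{equation}
see~\cite{F,EGKP}. Such results rest on test functions~\cite{MP}, which do not distinguish the equation from the inequality. For the inequality, the range~\eqref{fujita} cannot be enlarged even in the whole space. Indeed, for larger $\lambda$ small non-negative data generate global solutions~\cite{GP}, and their extensions by zero satisfy the inequality in $\R^{n+1}$.

The rate of blow-up, however, is controlled by the Liouville theorem for the equation~\cite{PQS}. For the heat equation, $k=1$ and $m=2$, Quittner~\cite{Q} proved the long-standing conjecture that there are no positive entire solutions for $1<\lambda<\lambda_S$. His proof uses positivity and the Giga--Kohn energy~\cite{GK}, neither of which is available for $m\ge4$. To our knowledge, for $m\ge4$ both the Liouville theorem and the upper bound for the blow-up rate have been known only in the range~\eqref{fujita}, by the work of Pan and Xing~\cite{PX}. Particular blow-up solutions and formal scenarios are discussed in~\cite{GNZ,Gal}.

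We pass from the Fujita exponent to the optimal exponent $\lambda_S$ for the polyharmonic operator, for all $m$, all $n$, and all odd $k$. In contrast to the exponent for the inequality, the answer does not depend on $k$. For general operators we find a new phenomenon. The Liouville theorem holds up to $\lambda_S$ for every $\A$ if $n\le m+2$. If $n\ge m+3$, it fails below $\lambda_S$ as soon as $E$ takes a negative value.

Several ideas come from earlier work. Bounding a solution by its energy dissipation, through the elliptic Liouville theorem and a doubling argument~\cite{PQS}, is due to Quittner~\cite{Q}. Guo, Ouyang, and Xie~\cite{GOX} combined such a bound with a local energy inequality for the equation $(\partial_t-\Delta)^su=u^\lambda$, $0<s<1$. Their scheme is the closest to our Lemmas~\ref{L2} and~\ref{L3}. Lemma~\ref{L5} extends the theorem of Lin~\cite{Lin} and Wei and Xu~\cite{WX} by the method of moving spheres~\cite{Li,DQ}. Lemma~\ref{L6} follows the strategy of a Pohozaev identity on well-chosen spheres, used for second-order systems in~\cite{S,QS}. The proof of Theorem~\ref{T3} uses a truncation in the spirit of~\cite{DF} and the known influence of the regular part of the Green function on nearly critical problems~\cite{Han}.

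The results are stated in Section~\ref{main}. Section~\ref{prelim} contains three groups of lemmas. Lemmas~\ref{L1}--\ref{L3} show that $|\partial_t^{(k+1)/2}u|^2$ acts as a dissipation which controls the solution. Lemmas~\ref{L4}--\ref{L6} exclude stationary solutions. Lemmas~\ref{L7}--\ref{L9} prepare the construction of periodic solutions. The theorems are proved in Section~\ref{proofs}.

\section{Main results}\label{main}

\begin{theorem}\label{T1}
Let $\A=(-\Delta)^{m/2}$ and $f\in\F(\lambda_1,\lambda_2)$, where $\lambda_2<\lambda_S$. Then every entire solution of~\eqref{eq} is trivial. Moreover, every solution in an arbitrary open set $D$ satisfies
\begin{equation}\label{univ}
f(|u(z)|)\le\frac{C\,|u(z)|}{d^m(z)},\qquad z\in D,
\end{equation}
where $C$ does not depend on $u$, $D$, or $f\in\F(\lambda_1,\lambda_2)$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\A$ be arbitrary and $f(\zeta)=\zeta^\lambda$, where $1<\lambda<\lambda_S$ and
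\begin{equation}\label{cond}
(n-m-1)\lambda<n-1.
\end{equation}
Then both conclusions of Theorem~\ref{T1} hold.
\end{theorem}

\begin{theorem}\label{T3}
Let $n\ge m+3$, and let $E(e)<0$ for some unit vector $e$. Then for all $\lambda<\lambda_S$ sufficiently close to $\lambda_S$ the equation $\A u=|u|^\lambda$ has a non-trivial bounded solution in $\R^n$. It is periodic in the direction $e$ and tends to zero as the distance from the line $\R e$ tends to infinity.
\end{theorem}

Theorems~\ref{T1} and~\ref{T2} are deduced from the following principle.

\begin{theorem}\label{T4}
Let $\A$ be arbitrary and $1<\lambda_1\le\lambda_2<\lambda_S$. The following statements are equivalent:
\begin{itemize}
\item[(i)] for every $f\in\F(\lambda_1,\lambda_2)$, every bounded solution of
\begin{equation}\label{stat}
\A u=f(|u|)\quad\mbox{in }\R^n
\end{equation}
is trivial;
\item[(ii)] for every $f\in\F(\lambda_1,\lambda_2)$, every entire solution of~\eqref{eq} is trivial;
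\item[(iii)] estimate~\eqref{univ} holds with a constant independent of $u$, $D$, and $f\in\F(\lambda_1,\lambda_2)$.
\end{itemize}
\end{theorem}

We record three consequences for $f(\zeta)=\zeta^\lambda$, $\lambda>1$.

\begin{corollary}\label{C1}
The equation $\partial_t^ku+(-\Delta)^{m/2}u=|u|^\lambda$ has a non-trivial entire solution if and only if $\lambda\ge\lambda_S$.
\end{corollary}

\begin{corollary}\label{C2}
Let $\lambda<\lambda_S$, and let either $\A=(-\Delta)^{m/2}$ or~\eqref{cond} hold. Then every solution in $\R^n\times(0,T)$, $0<T\le\infty$, satisfies
$$
|u(x,t)|\le C\min\{t,T-t\}^{-k/(\lambda-1)},
$$
where $C$ does not depend on $u$ or $T$.
\end{corollary}

\begin{corollary}\label{C3}
Let $m\ge4$. All entire solutions are trivial for every operator $\A$ of order $m$ and every $\lambda\in(1,\lambda_S)$ if and only if $n\le m+2$.
\end{corollary}

Corollary~\ref{C1} follows from Theorem~\ref{T1}, since $(-\Delta)^{m/2}u=u^\lambda$ has a positive classical solution in $\R^n$ whenever $n>m$ and $\lambda\ge\lambda_S$, see~\cite{LGZ}. Corollary~\ref{C2} is estimate~\eqref{univ} in a strip. For $k=1$ it says that blow-up is always of type~I and that all global solutions decay at least like $t^{-1/(\lambda-1)}$. The blow-up rate is attained by the solution $c\,(T-t)^{-k/(\lambda-1)}$. Finally, if $n\le m+2$, then $\lambda<\lambda_S$ implies~\eqref{cond}. Hence Corollary~\ref{C3} follows from Theorems~\ref{T2} and~\ref{T3} and the next example.

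\begin{example}
Operators with sign-changing fundamental solutions are known, see~\cite{Dav,GRS}. Here is one for each $m\ge4$ and $n\ge m+3$. Write $\xi=(\xi_1,\xi')$ and put
$$
a(\xi)=\xi_1^m-\xi_1^2|\xi'|^{m-2}+|\xi'|^m.
$$
By Young's inequality, $a>0$ outside the origin. If $n=m+3$, Fourier inversion in polar coordinates gives
$$
E(e_1)=-\frac1{2(2\pi)^{n-1}}\int_{|\xi|=1}\frac{\delta''(\xi_1)}{a(\xi)}\,dS
=-\frac1{2(2\pi)^{n-1}}\int_{|\xi'|=1}\partial_{\xi_1}^2\frac1a\,(0,\xi')\,dS.
$$
The last integrand equals $2$, so $E(e_1)<0$. If $n>m+3$, the integral of $E$ over the last $n-m-3$ variables is the fundamental solution in dimension $m+3$. Thus $E$ again takes negative values.
\end{example}

\begin{example}
Theorem~\ref{T1} applies to sums of powers $\zeta^\lambda$ with $1<\lambda<\lambda_S$. For such $\lambda$ it also applies to $\zeta^\lambda\log^\delta(b+1/\zeta)$ with any $\delta\in\R$ and large $b$, and to $\zeta^\lambda\exp(\eps\sin\log\zeta)$ with small $\eps$.
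\end{example}

\begin{remark}
Local boundedness cannot be dropped. If $n>m$ and $\lambda>n/(n-m)$, then $c\,|x|^{-m/(\lambda-1)}$ solves the equation of Corollary~\ref{C1} in the sense of distributions for some $c>0$. The parity of $k$ also matters. The equation $u_{tt}-\Delta u=|u|^\lambda$ with $n=3$ has non-trivial entire solutions for all $\lambda>1+\sqrt2$, see~\cite{J}, whereas $\lambda_S=5$.
\end{remark}

\section{Preliminary and auxiliary statements}\label{prelim}

The letters $C$ and $\sigma$ denote positive constants which may change from line to line. Unless we say otherwise, they depend only on $n$, $a$, $k$, $\lambda_1$, and $\lambda_2$. We write $\F=\F(\lambda_1,\lambda_2)$, always with $\lambda_2<\lambda_S$, and put
$$
P=\partial_t^k+\A,\qquad l=\frac{k+1}2,\qquad\varkappa_0=\min\{1,\varkappa\},\qquad s=n-m.
$$
Note that $2l\varkappa=m+\varkappa$. The number $j\varkappa+|\alpha|$ is called the weight of the derivative $\partial_t^j\partial_x^\alpha$. Derivatives of weight less than $m$, including the function itself, are called lower derivatives.

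\begin{lemma}\label{L1}
Let $|v|\le1$ and $|Pv|\le1$ in $Q_2$. Then the lower derivatives of $v$ are continuous in $Q_1$, with a bound and a modulus of continuity independent of $v$. The derivatives of weight $m$ belong to $L_2(Q_1)$.
\end{lemma}

\begin{proof}
Since $k$ is odd, the symbol $P(\xi,\tau)=(i\tau)^k+a(\xi)$ vanishes only at the origin. It is homogeneous of degree $m$ under the dilations $(r\xi,r^\varkappa\tau)$. Let $\chi\in C_0^\infty(\R^{n+1})$ equal one near the origin, and let $K$ be the inverse Fourier transform of $(1-\chi)/P$. A dyadic decomposition gives
$$
K(x,t)=\sum_{j\ge0}2^{j(N-m)}K_0(2^jx,2^{j\varkappa}t)
$$
with a Schwartz function $K_0$. Hence the lower derivatives of $K$ are integrable, and $K$ agrees with a Schwartz function outside any neighborhood of the origin. Its derivatives of weight $m$ have bounded Fourier transforms. Cutting $K$ off near the origin, we obtain a kernel $K_1$ with the same properties, with small support, and with $PK_1=\delta-K_2$, where $K_2\in C_0^\infty$. Then $v=K_1*Pv+K_2*v$ in $Q_1$. The assertions follow from the continuity of translations in $L_1$ and from Plancherel's theorem.
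\end{proof}

For $f\in\F$ we put
$$
\omega(M)=\Bigl(\frac{f(M)}M\Bigr)^{1/m},\quad\omega(0)=0,\qquad H(M)=M\omega^{l\varkappa}(M).
$$
The logarithmic derivative $M\omega'(M)/\omega(M)$ lies between $(\lambda_1-1)/m$ and $(\lambda_2-1)/m$ almost everywhere. Since $(n-m)(\lambda_2-1)<2m$, the logarithmic derivative of $H^2\omega^{-N}=M^2\omega^{m-n}$ has a positive lower bound. We can therefore fix $q\in(1,2)$ and $\gamma>0$, independent of $f$, such that
\begin{equation}\label{mono}
M^{-\gamma}\Phi(M)\ \mbox{ is non-decreasing, where }\ \Phi=H^q\omega^{-N}.
\end{equation}
If $f(1)=1$, then we also have
\begin{equation}\label{Hb}
H(M)\le\omega^b(M)\quad\mbox{for } M\ge1,\qquad b=l\varkappa+\frac m{\lambda_1-1}.
\end{equation}

If $u$ solves~\eqref{eq} and $M>0$, then
\begin{equation}\label{scale}
v(x,t)=\frac1M\,u\Bigl(x_0+\frac x{\omega(M)},\,t_0+\frac t{\omega^\varkappa(M)}\Bigr)
\end{equation}
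solves~\eqref{eq} with the nonlinearity $f(M\zeta)/f(M)$. The latter belongs to $\F_1=\{g\in\F:g(1)=1\}$. By the Arzel\`a--Ascoli theorem, $\F_1$ is compact for locally uniform convergence.

For a solution $u$, let $G=|\partial_t^lu|$, and let $U(z)$ be the least $M\ge0$ such that
$$
|\partial_t^j\partial_x^\alpha u(z)|\le M\omega^{j\varkappa+|\alpha|}(M)
$$
for all lower derivatives. Thus $|u|\le U$. By Lemma~\ref{L1}, $U$ is continuous and $G\in L_{2,loc}$.

\begin{lemma}\label{L2}
Assume statement (i) of Theorem~\ref{T4}. There is a constant $A$ with the following property. If $u$ solves~\eqref{eq} with $f\in\F$, $M=U(z)>0$, and the closure of $Q=Q_{A/\omega(M)}(z)$ lies in $D$, then
$$
\int_QG^q\,dx\,dt\ge\sigma\,\Phi(M).
$$
\end{lemma}

\begin{proof}
For an integer $j\ge1$, consider the solutions $v$ in $Q_j$, with a nonlinearity from $\F_1$, such that $|v|\le2^{m/(\lambda_1-1)}$ and some lower derivative of $v$ has modulus one at the origin. We claim that, for some $j$, all of them satisfy
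\begin{equation}\label{claim}
\int_{Q_j}|\partial_t^lv|^q\,dx\,dt\ge1/j.
\end{equation}
Otherwise Lemma~\ref{L1} and the compactness of $\F_1$ give, as $j\to\infty$, a non-trivial bounded entire solution $v$ with $\partial_t^lv=0$. Being a bounded polynomial in $t$, it does not depend on $t$. This contradicts (i).

Fix such a $j$ and put $A=j\max\{2,(1-2^{-\varkappa})^{-1/\varkappa}\}$. Let $z_0=z$. Given $z_i$, put $r_i=j/\omega(U(z_i))$ and choose, if possible, $z_{i+1}\in Q_{r_i}(z_i)$ with $\omega(U(z_{i+1}))>2\omega(U(z_i))$. Since $r_i\le2^{-i}r_0$, all these cylinders lie in $Q$. As $U$ is bounded in $Q$, the process stops at some $z_i$. Then $M'=U(z_i)\ge M$ and $U\le2^{m/(\lambda_1-1)}M'$ in $Q_{r_i}(z_i)$. Hence~\eqref{claim} applies to the function~\eqref{scale} formed with $z_i$ and $M'$. It gives $\int_QG^q\ge\Phi(M')/j$, and $\Phi(M')\ge\Phi(M)$ by~\eqref{mono}.
\end{proof}

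\begin{lemma}\label{L3}
Let $u$ solve~\eqref{eq} with $f\in\F_1$. Put $Y=1+G+H(U)$ and $\theta=\varkappa_0/b\in(0,1)$. Then
$$
\int G^2\varphi\,dx\,dt\le C\|\varphi\|_{C^{m+k}}\int_{\operatorname{supp}\varphi}Y^{2-\theta}\,dx\,dt
$$
for every $\varphi\in C_0^\infty(D)$.
\end{lemma}

\begin{proof}
Let $F(\zeta)=\int_0^\zeta f(|\eta|)\,d\eta$. Multiplying~\eqref{eq} by $\varphi u_t$, we obtain
$$
\int\varphi u_t\,\partial_t^ku+\int\varphi u_t\,\A u=-\int F(u)\varphi_t.
$$
Since $k=2l-1$ and $\A$ is symmetric,
\begin{align*}
\int\varphi u_t\,\partial_t^ku&=(-1)^{l-1}\int\partial_t^lu\;\partial_t^{l-1}(\varphi u_t),\\
2\int\varphi u_t\,\A u&=-\int\varphi_tu\,\A u-\int u_t\,\bigl(\A(\varphi u)-\varphi\A u\bigr).
\end{align*}
These identities hold for smooth functions and involve only derivatives of weight at most $m$. By Lemma~\ref{L1} and mollification, they hold for $u$.

We expand by the Leibniz rule and integrate by parts once in $x$ in the term $\int\varphi_tu\,\A u$. This expresses $\int G^2\varphi$ as a sum of integrals of derivatives of $\varphi$ multiplied by expressions of three kinds:
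\begin{itemize}
\item[(a)] $F(u)$, which satisfies $|F(u)|\le U^2\omega^m(U)$;
\item[(b)] products of two lower derivatives of total weight at most $m+\varkappa-\varkappa_0$;
\item[(c)] if $k=1$, the products $u_t\,\partial_x^\alpha u$ with $|\alpha|\le m-1$.
\end{itemize}
Where $U\le1$, these expressions do not exceed $1+G$. Where $U>1$, those of kinds (a) and (b) do not exceed $H^2(U)\omega^{-\varkappa_0}(U)$, and those of kind (c) do not exceed $GH(U)\omega^{-1}(U)$. By~\eqref{Hb}, all of them are at most $Y^{2-\theta}$.
\end{proof}

We turn to the stationary equation. Put $\beta=m/(\lambda_2-1)$. The condition $\lambda_2<\lambda_S$ means that $\beta>s/2$.

\begin{lemma}\label{L4}
Let $u$ be a bounded solution of~\eqref{stat} with $f\in\F$, and let $\nu=f(|u|)$. Then
\begin{equation}\label{morrey}
\int_{B_R(x)}\nu\le CR^{s-\beta},\qquad\int_{B_R(x)}|u|\le CR^{n-\beta}
\end{equation}
for all $x$ and $R>0$. The constant may depend on $f$ and $\sup|u|$, but is independent of $u$ if $f(\zeta)=\zeta^{\lambda_2}$. If $n\le m$, then $u=0$. If $n>m$, then $u=E*\nu$.
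\end{lemma}

\begin{proof}
Since $u$ is bounded, $|u|^{\lambda_2}\le C\nu$. Let $\varphi$ be a large power of a standard cut-off function which equals one in $B_R(x)$ and is supported in $B_{2R}(x)$. Then $|\A\varphi|\le CR^{-m}\varphi^{1/\lambda_2}$, and so
$$
\int\nu\varphi=\int u\,\A\varphi\le CR^{-m+n(1-1/\lambda_2)}\Bigl(\int\nu\varphi\Bigr)^{1/\lambda_2}.
$$
This gives the first estimate in~\eqref{morrey}, and H\"older's inequality gives the second. If $n\le m$, we let $R\to\infty$. If $n>m$, then $|E|*\nu$ is bounded, and its mean over $B_R$ is $O(R^{-\beta})$. The bounded function $u-E*\nu$ is annihilated by $\A$ and is therefore constant. Its means tend to zero, so it vanishes.
\end{proof}

\begin{lemma}\label{L5}
If $\A=(-\Delta)^{m/2}$ and $f\in\F$, then every bounded solution of~\eqref{stat} is trivial.
\end{lemma}

\begin{proof}
Suppose that $u\ne0$. By Lemma~\ref{L4}, $n>m$ and $u=E*f(u)>0$, where $E=c|x|^{-s}$ with $c>0$. For $r>0$ put $x^*=r^2x/|x|^2$, $u_r(x)=(r/|x|)^su(x^*)$, and $w_r=u-u_r$. The change of variable $y\mapsto y^*$ outside $B_r$ gives
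$$
w_r(x)=\int_{B_r}K_r(x,y)\Bigl(f(u(y))-\Bigl(\frac r{|y|}\Bigr)^{n+m}f(u(y^*))\Bigr)dy,\qquad0<|x|<r,
$$
where $K_r(x,y)=E(x-y)-(r/|x|)^sE(x^*-y)$. We have $0<K_r(x,y)<E(x-y)$, because
$$
\frac{|x|^2}{r^2}|x^*-y|^2-|x-y|^2=\frac{(r^2-|x|^2)(r^2-|y|^2)}{r^2}.
$$
With $\vartheta=(r/|y|)^s>1$, the definition of $\F$ yields
$$
\Bigl(\frac r{|y|}\Bigr)^{n+m}f(u(y^*))=\vartheta^{\lambda_S}f\Bigl(\frac{u_r(y)}\vartheta\Bigr)\ge\vartheta^{\lambda_S-\lambda_2}f(u_r(y))>f(u_r(y)).
$$
Let $L$ be the Lipschitz constant of $f$ on $[0,\sup u]$, and let $W_r=\{y\in B_r\setminus\{0\}:w_r(y)>0\}$. Then
$$
w_r(x)<L\int_{W_r}E(x-y)w_r(y)\,dy\le CL\,(\operatorname{mes}W_r)^{m/n}\sup_{B_r\setminus\{0\}}(w_r)_+.
$$
The supremum is finite. Hence there is $\eps>0$, independent of $r$, such that $\operatorname{mes}W_r<\eps$ implies $w_r<0$ in $B_r\setminus\{0\}$.

Consider the set of those $r>0$ for which $W_r$ is empty. It contains all small $r$ and is closed by continuity. It is open by the strict inequality just proved and dominated convergence. Thus $W_r$ is always empty. Taking $|y|>1$, $x=y/|y|$, and $r^2=|y|$, we find $u(y)\ge|y|^{-s/2}\min_{|x|=1}u(x)$. This contradicts~\eqref{morrey}, since $\beta>s/2$.
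\end{proof}

\begin{lemma}\label{L6}
Under the assumptions of Theorem~\ref{T2}, every bounded solution of $\A u=|u|^\lambda$ in $\R^n$ is trivial.
\end{lemma}

\begin{proof}
We take $\lambda_1=\lambda_2=\lambda$ and $\nu=|u|^\lambda$. By Lemma~\ref{L4}, we may assume that $s\ge1$ and $u=E*\nu$. Condition~\eqref{cond} means that $\beta>s-1$. We shall prove that
\begin{equation}\label{feed}
\int_{B_1}|u|^{\lambda+1}\le CJ^\vartheta,\qquad J=1+\int_{B_4}|u|^{\lambda+1},
\end{equation}
where $C$ and $\vartheta\in(0,1)$ do not depend on $u$. This suffices. Indeed, apply~\eqref{feed} to the solutions $R^\beta u(Rx)$. The function $X(R)=1+R^{2\beta-s}\int_{B_R}|u|^{\lambda+1}$ then satisfies $\log X(R)\le C+\vartheta\log X(4R)$. Since $X$ grows at most polynomially, iteration shows that $X$ is bounded. As $2\beta>s$, we get $u=0$.

By~\eqref{morrey} and the weak type inequality for the one-dimensional maximal function, there is $\rho\in(2,3)$ such that the shells $\Sigma_h=\{x:||x|-\rho|<h\}$ satisfy
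\begin{equation}\label{shell}
\int_{\Sigma_h}\nu\le Ch,\qquad\int_{\Sigma_h}|u|^{\lambda+1}\le CJh,\qquad0<h\le1.
\end{equation}
Let $0<\eps\le1/4$. Take a smooth radial function $0\le\varphi\le1$ which equals one in $B_\rho$, vanishes outside $B_{\rho+\eps}$, and satisfies $|\nabla\varphi|\le2/\eps$. Below, double integrals are taken with respect to $\nu(x)\nu(y)\,dx\,dy$.

We compute $\int\varphi\nu\,x\cdot\nabla u$ in two ways. First, $\nu\nabla u=\nabla(\nu u)/(\lambda+1)$. Second, $\nabla u=\nabla E*\nu$, where $\nabla E$ is odd and $x\cdot\nabla E=-sE$. Symmetrizing in $x$ and $y$, we obtain
\begin{align*}
\Bigl(\frac n{\lambda+1}-\frac s2\Bigr)\int\varphi\nu u
={}&-\frac1{\lambda+1}\int\nu u\,x\cdot\nabla\varphi\\
&-\frac14\iint(\varphi(x)-\varphi(y))\,(x+y)\cdot\nabla E(x-y).
\end{align*}
The coefficient on the left is positive. With $\psi=\sqrt\varphi$ we have
$$
\int\varphi\nu u=\iint\psi(x)\psi(y)E(x-y)+\frac12\iint(\psi(x)-\psi(y))^2E(x-y).
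$$
Although $E$ may change sign, its Fourier transform is at least $\sigma|\xi|^{-m}$. Hence the first term on the right is at least
$$
\sigma\iint\frac{\psi(x)\psi(y)}{|x-y|^s}\ge\sigma\iint_{B_1\times B_2}\frac1{|x-y|^s}\ge\sigma\int_{B_1}|u|^{\lambda+1}-C.
$$
In the last step we used $|u|\le|E|*\nu$ and~\eqref{morrey}. Now $(\psi(x)-\psi(y))^2\le|\varphi(x)-\varphi(y)|$, and $|x+y|\le8+|x-y|$ whenever $\varphi(x)\ne\varphi(y)$. Therefore
$$
\int_{B_1}|u|^{\lambda+1}\le C+C\iint\Bigl(\frac{\mathbf 1_{\Sigma_\eps}(x)}\eps+|\varphi(x)-\varphi(y)|\Bigl(1+\frac1{|x-y|}\Bigr)\Bigr)\frac1{|x-y|^s}.
$$

We split this integral according to the size of $|x-y|$. The region $|x-y|\ge1/2$ contributes at most $C$, by~\eqref{morrey} and~\eqref{shell}. If $h/2\le|x-y|<h$ with $\eps\le h\le1/2$, the integrand vanishes unless both points lie in $\Sigma_{2h}$. Such a region contributes at most $Ch^{1-s}$. By Young's convolution inequality, the region $|x-y|<\eps$ contributes at most
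$$
\frac C\eps\,\bigl\||x|^{-s}\bigr\|_{L_{(\lambda+1)/2}(B_\eps)}\|\nu\|^2_{L_{(\lambda+1)/\lambda}(\Sigma_{2\eps})}
\le C\eps^{-1-s+2n/(\lambda+1)}(J\eps)^{2\lambda/(\lambda+1)}.
$$
Summing over dyadic $h$, we arrive at
$$
\int_{B_1}|u|^{\lambda+1}\le C\eps^{1-s}\log\frac1\eps+CJ\bigl(J\eps^{2\beta-s+1}\bigr)^{(\lambda-1)/(\lambda+1)}.
$$
Since $\beta>s-1$, there is $c$ with $s-1<c<2\beta-s+1$. The choice $\eps=J^{-1/c}/4$ gives~\eqref{feed}.
\end{proof}

In the rest of this section the assumptions of Theorem~\ref{T3} are in force, so $s\ge3$. After a rotation, $e=e_1$. We write $x=(x_1,x')$ and put
$$
\Omega=(\R/\mathbb Z)\times\R^{n-1},\qquad\Gamma(x)=\sum_{j\in\mathbb Z}E(x+je_1),\qquad\Theta(x)=(1+|x'|)^{1-s}.
$$
The function $E-\Gamma$ is smooth near the origin, where it takes the value $-2E(e_1)\sum_{j\ge1}j^{-s}>0$. Fix $\rho\in(0,1/10)$ such that
\begin{equation}\label{sign}
\sigma\le E-\Gamma\le C\quad\mbox{in } B_{3\rho}.
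\end{equation}
Small balls are regarded as subsets of both $\R^n$ and $\Omega$. The inequality $s>2$ is equivalent to $\lambda_S(s-1)>n-1$. Fix $\lambda_0<\lambda_S$ with $\lambda_0(s-1)>n-1$, and let $\lambda\in[\lambda_0,\lambda_S)$. From now on, constants do not depend on $\lambda$ or on the parameter $r$ introduced below. For convolution on $\Omega$ we have
\begin{equation}\label{conv}
(|\Gamma|*\Theta^\lambda)(x)\le C\int_{\R^{n-1}}\frac{dy'}{|x'-y'|^{s-1}(1+|y'|)^{\lambda_0(s-1)}}\le C\Theta(x).
\end{equation}

Let $\mathcal H$ be the completion of $C_0^\infty(\Omega)$ in the norm $\|w\|^2=\int_\Omega w\A w$, which is equivalent to $\int_\Omega|\nabla^{m/2}w|^2$. Since $n-1>m$, Hardy's inequality in $x'$ gives $\int_\Omega|x'|^{-m}w^2\le C\|w\|^2$. Consequently, $\mathcal H\subset H^{m/2}_{loc}\subset L_{\lambda_S+1,loc}$, and the embedding of $\mathcal H$ in $L_1(\Omega,\Theta^{\lambda_0}dx)$ is compact. The analogous norm on $\R^n$ is denoted by $\|\cdot\|_{\R^n}$.

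For $0<r<\rho/2$ we truncate the nonlinearity:
$$
g(x,\zeta)=\begin{cases}
|\zeta|^\lambda&\mbox{if }\zeta\ge0,\ x\in B_r,\ \mbox{ or if }\zeta\le0,\ x\in B_{2\rho},\\
\min\{|\zeta|,r\Theta(x)\}^\lambda&\mbox{otherwise.}
\end{cases}
$$
With $w_\pm=\max\{\pm w,0\}$, put
$$
\G(w)=(\lambda+1)\int_\Omega\int_0^{w(x)}g(x,\zeta)\,d\zeta\,dx,\qquad
\G_0(w)=\int_{B_r}w_+^{\lambda+1}-\int_{B_{2\rho}}w_-^{\lambda+1}.
$$
Then
\begin{equation}\label{GG}
|\G(w)-\G_0(w)|+\Bigl|\int_\Omega g(x,w)w-\G_0(w)\Bigr|\le Cr\int_\Omega\Theta^{\lambda_0}|w|.
\end{equation}
Since $\lambda<\lambda_S$, the functional $\G$ is weakly sequentially continuous on $\mathcal H$. Thus
$$
V=\max_{\|w\|\le1}\G(w)
$$
is attained. We compare $V$ with $S=S(2\rho)$, where
$$
S(R)=\sup\Bigl\{\int_{B_R}w_+^{\lambda+1}-\int_{\R^n}w_-^{\lambda+1}:\ \|w\|_{\R^n}\le1\Bigr\}.
$$
By scaling, $S(R)=R^{s(\lambda_S-\lambda)/2}S(1)$. By Sobolev's inequality, $\sigma\le S\le C$.

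\begin{lemma}\label{L7}
For every fixed $r$, $\liminf_{\lambda\to\lambda_S}V/S\ge1$.
\end{lemma}

\begin{proof}
Let $R<r/3$. Take smooth non-negative functions $\chi_1$, $\chi_2$ of the variable $\log(r/|x|)/\log(r/R)$ such that $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ in $B_R$, and $\chi_1$ is supported in $B_r$. Then $|\nabla^j\chi_i|\le C|x|^{-j}/\log(r/R)$ for $1\le j\le m$. The squared norm is the integral of a quadratic form in $\nabla^{m/2}w$. Hence the Leibniz rule and Hardy's inequalities give
$$
\|\chi_1w\|_{\R^n}^2+\|\chi_2w\|_{\R^n}^2\le\Bigl(1+\frac C{\log(r/R)}\Bigr)\|w\|_{\R^n}^2.
$$
The function $\chi_1w$ can be regarded as an element of $\mathcal H$, and
$$
\G(c\chi_1w)\ge c^{\lambda+1}\Bigl(\int_{B_R}w_+^{\lambda+1}-\int_{\R^n}w_-^{\lambda+1}\Bigr),\qquad c>0.
$$
Therefore $V\ge(1+C/\log(r/R))^{-(\lambda+1)/2}S(R)$. Let $\lambda\to\lambda_S$ and then $R\to0$.
\end{proof}

Fix a sufficiently small $r_0<\rho/2$. A pair $(r,\lambda)$ is called admissible if $r\le r_0$ and $V\ge3S/4$. Let $u$ be any maximizer for an admissible pair. If $\|u\|<1$, then $g(x,u)=0$ and so $u=0$, which is impossible. Thus $\|u\|=1$, and the Lagrange multiplier rule together with~\eqref{GG} gives
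\begin{equation}\label{EL}
\A u=\nu,\qquad\nu=\frac{g(x,u)}\Lambda\ge0,\qquad\Lambda=\int_\Omega g(x,u)u\ge\frac{2S}3.
\end{equation}
As $\lambda$ is subcritical, the usual elliptic bootstrap shows that $u$ is continuous. Hence $\nu/\Theta^\lambda$ is bounded, and so is $(\Gamma*\nu)/\Theta$, by~\eqref{conv}. The difference $u-\Gamma*\nu$ is a tempered distribution on $\R^n$ annihilated by $\A$, and thus a polynomial. It is square integrable on $\Omega$ with the weight $(1+|x'|)^{-m}$, so it vanishes. Therefore $u=\Gamma*\nu$. We denote
$$
\mu=\int_\Omega\nu\,dx.
$$
In particular, $\int_B|u|\le C\mu$ for every ball $B$ of radius at most one.

\begin{lemma}\label{L8}
Let $(r_j,\lambda_j)$ be admissible pairs with $r_j\to r_*\ge0$ and $\lambda_j\to\lambda_S$. Suppose that corresponding maximizers $u_j$ tend to zero weakly in $\mathcal H$. Then $\mu_j\to0$, and there are a subsequence and a point $y$, $|y|\le r_*$, with the following property. For every $\eps\in(0,\rho]$ and all large $j$,
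\begin{equation}\label{tail}
|u_j|\le C_\eps\mu_j\Theta\quad\mbox{in }\Omega\setminus B_\eps(y),
\end{equation}
where $C_\eps$ does not depend on $j$.
\end{lemma}

\begin{proof}
By Rellich's theorem and dominated convergence, $\mu_j\to0$. Along a subsequence, the measures $|u_j|^{\lambda_S+1}dx$ converge vaguely to a measure $\Pi$. By~\eqref{GG}, $\G_0(u_j)=V_j+o(1)\ge\sigma$. Hence the support of $\Pi$ contains a point $y$ with $|y|\le r_*$.

We show that it contains no other point. Otherwise, separate the two points by a small sphere of $\Pi$-measure zero centered at $y$. Given $\eta>0$, surround the sphere by a thin closed shell of $\Pi$-measure less than $\eta$. Take smooth $\chi_1,\chi_2\ge0$ with $\chi_1^2+\chi_2^2=1$ such that $\chi_1=1$ on the inner side of the shell and $\chi_1=0$ on the outer side. By Rellich's theorem, $\|\chi_1u_j\|^2+\|\chi_2u_j\|^2\to1$. By the local Sobolev inequality, both terms are at least $c>0$ for large $j$, where $c$ does not depend on $\eta$. The functions $\chi_iu_j/\|\chi_iu_j\|$ tend weakly to zero, so~\eqref{GG} yields $\G_0(\chi_iu_j)\le V_j\|\chi_iu_j\|^{\lambda_j+1}+o(1)$. Therefore
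$$
V_j\le\G_0(\chi_1u_j)+\G_0(\chi_2u_j)+\eta+o(1)\le(1-c)^{(\lambda_0-1)/2}V_j+\eta+o(1),
$$
which is false for small $\eta$.

Next, the functions $u_j$ are uniformly bounded on compact subsets of $\Omega\setminus\{y\}$. If not, the point selection in the proof of Lemma~\ref{L2} gives points $x_j$ in such a compact set with $M_j=|u_j(x_j)|\to\infty$ and $|u_j|\le2M_j$ in $B_{h_j}(x_j)$, where $h_j=M_j^{(1-\lambda_j)/m}$. Since $|\A u_j|\le C|u_j|^{\lambda_j}$, Lemma~\ref{L1} shows after rescaling that $|u_j|\ge M_j/2$ in $B_{\sigma h_j}(x_j)$. The integral of $|u_j|^{\lambda_S+1}$ over this ball is at least $\sigma M_j^{n(\lambda_S-\lambda_j)/m}\ge\sigma$. This is impossible, since $\Pi$ is supported at $y$.

Thus $|\A u_j|$ is bounded by a multiple of $|u_j|$ on each such compact set. The interior elliptic estimate of the supremum by the $L_1$ norm now gives $|u_j|\le C_\eps\mu_j$ in $B_{3\rho}\setminus B_\eps(y)$. Finally, let $X_j=\sup_{\Omega\setminus B_{2\rho}}|u_j|/\Theta<\infty$. Outside $B_{2\rho}$ we have $\nu_j\le Cr_0^{\lambda_0-1}X_j\Theta^{\lambda_j}$. By~\eqref{conv},
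$$
|u_j|\le|\Gamma|*\nu_j\le C\mu_j\Theta+Cr_0^{\lambda_0-1}X_j\Theta\quad\mbox{in }\Omega\setminus B_{3\rho}.
$$
Since $r_0$ is small, $X_j\le C_\eps\mu_j+X_j/2$, and~\eqref{tail} follows.
\end{proof}

The next lemma is the only place where the sign in~\eqref{sign} is used.

\begin{lemma}\label{L9}
There is $r\in(0,r_0]$ such that, for all $\lambda$ close to $\lambda_S$, the pair $(r,\lambda)$ is admissible and every maximizer satisfies
\begin{equation}\label{gap}
S-V\ge\sigma\mu^2.
\end{equation}
\end{lemma}

\begin{proof}
Take any admissible pairs with $r_j\to0$ and $\lambda_j\to\lambda_S$, and any maximizers $u_j$. In view of Lemma~\ref{L7}, it suffices to prove~\eqref{gap} along a subsequence, with $\sigma$ independent of the chosen sequence.

We may assume that $u_j\to w$ weakly and almost everywhere. Test~\eqref{EL} with $w$. The contributions of $B_{r_j}$ and of the truncated part of $g$ tend to zero. The functions $(u_j)_-^{\lambda_j}$ are bounded in $L_{1+1/\lambda_S}(B_{2\rho})$ and so converge weakly to $w_-^{\lambda_S}$. Hence
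$$
\lim_{j\to\infty}\Lambda_j\,(u_j,w)_{\mathcal H}=-\int_{B_{2\rho}}w_-^{\lambda_S+1}\le0,
$$
and $w=0$. Lemma~\ref{L8} therefore applies with $y=0$. Dropping the index $j$, we have $\mu\to0$ and
$$
u=O(\mu)\,\Theta,\qquad\nu=O(\mu^\lambda)\,\Theta^\lambda\qquad\mbox{in }\Omega\setminus B_\rho.
$$

Consider the function $v=E*(\nu\mathbf 1_{B_\rho})$ on $\R^n$. By~\eqref{conv},
$$
v-u=(E-\Gamma)*(\nu\mathbf 1_{B_\rho})+O(\mu^\lambda)\quad\mbox{in } B_{2\rho}.
$$
By~\eqref{sign}, for large $j$ we have $\sigma\mu\le v-u\le C\mu$ in $B_{2\rho}$. Thus the number $Z=\int_{B_\rho}\nu\,(v-u)$ lies between $\sigma\mu^2$ and $C\mu^2$. Since $\int_\Omega\nu u=1$,
$$
\|v\|_{\R^n}^2=\int_{B_\rho}\nu v=1+Z+o(\mu^2).
$$
We estimate the quantity $I=(\lambda+1)\int_{B_{2\rho}}\int_0^{v}g(x,\zeta)\,d\zeta\,dx$ from both sides. We have $|\partial_\zeta g|\le\lambda|\zeta|^{\lambda-1}$ and $\int_{B_{2\rho}}(|u|+\mu)^{\lambda-1}\to0$. The part of $\G(u)$ coming from $\Omega\setminus B_{2\rho}$ is $O(\mu^{\lambda+1})$. Taylor's formula and~\eqref{EL} thus give
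$$
I\ge V+(\lambda+1)\Lambda Z-o(\mu^2).
$$
On the other hand, only positive values are truncated in $B_{2\rho}$, and $|v|\le C\mu|x|^{-s}$ outside this ball. By the definition of $S$,
$$
I\le\int_{B_{2\rho}}|v|^\lambda v\le S\|v\|_{\R^n}^{\lambda+1}+\int_{\R^n\setminus B_{2\rho}}|v|^{\lambda+1}
\le S+\frac{\lambda+1}2SZ+o(\mu^2).
$$
Consequently, $S-V\ge(\lambda+1)(\Lambda-S/2)Z-o(\mu^2)$. Since $\Lambda\ge2S/3$, this proves~\eqref{gap}.
\end{proof}

\section{Proof of Theorems~\ref{T1}--\ref{T4}}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{T4}]
Applying~\eqref{univ} in arbitrarily large cylinders shows that (iii) implies (ii). Clearly, (ii) implies (i).

Assume (i). We first prove that $U(0)\le C$ for every solution in $Q_2$ with $f\in\F_1$. With $Y$ as in Lemma~\ref{L3}, put
$$
I(r)=\int_{Q_r}Y^2\,dx\,dt<\infty,\qquad\tfrac12\le r\le1.
$$
Let $1/2\le r_1<r_2\le1$, $r=(r_1+r_2)/2$, and $h=\sigma(r_2-r_1)^{1/\varkappa_0}$. If $\sigma$ is small, then $Q_h(z)\subset Q_r$ for all $z\in Q_{r_1}$. For such $z$ there are two possibilities. If $\omega(U(z))\le A/h$, then $H(U(z))\le Ch^{-b}$ by~\eqref{Hb}. Otherwise Lemma~\ref{L2} gives
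$$
H^q(U(z))\le C\,\mathcal M(G^q\mathbf 1_{Q_r})(z),
$$
where $\mathcal M$ is the maximal operator over the cylinders $Q_R(z)$, $R>0$. It is dominated by the composition of the Hardy--Littlewood operators in $x$ and in $t$. Since $q<2$, it is bounded in $L_{2/q}$. Hence
$$
I(r_1)\le Ch^{-2b}+C\int_{Q_r}G^2\,dx\,dt.
$$
We apply Lemma~\ref{L3} with a non-negative cut-off function which equals one in $Q_r$ and is supported in $Q_{r_2}$. Using H\"older's inequality and the fact that $Y\ge1$, we obtain
$$
I(r_1)\le C(r_2-r_1)^{-C}I^{1-\theta/2}(r_2).
$$
Thus the numbers $y_i=\log I(1-2^{-i})$, $i\ge1$, satisfy $y_i\le Ci+(1-\theta/2)y_{i+1}$. They form a bounded sequence, so
$$
y_1\le C\sum_{i\ge1}i\,(1-\theta/2)^{i-1}\le C.
$$
Now either $\omega(U(0))\le2A$, or Lemma~\ref{L2} gives $\Phi(U(0))\le CI(1/2)\le C$. By~\eqref{mono}, $\Phi(M)\ge M^\gamma$ for $M\ge1$. In both cases $U(0)\le C$.

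Finally, let $f\in\F$, let $u$ be a solution in $D$, and let $Q_{2R}(z)\subset D$. Choose $M$ with $\omega(M)=1/R$. The function~\eqref{scale} centered at $z$ is a solution in $Q_2$ with a nonlinearity from $\F_1$. Therefore $|u(z)|\le CM$, and so $\omega(|u(z)|)\le C/R$. Letting $2R\to d(z)$ gives~\eqref{univ}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
In the case of Theorem~\ref{T1}, statement (i) of Theorem~\ref{T4} is Lemma~\ref{L5}. In the case of Theorem~\ref{T2}, we take $\lambda_1=\lambda_2=\lambda$. Then $\F$ consists of the positive multiples of $\zeta^\lambda$, and the factor is removed by multiplying $u$ by a constant. Thus (i) follows from Lemma~\ref{L6}. In both cases Theorem~\ref{T4} gives (ii) and (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Fix $r$ as in Lemma~\ref{L9}. It suffices to show that every sequence $\lambda_j\to\lambda_S$, $\lambda_j<\lambda_S$, has a term for which the required solution exists. Let $u_j$ be maximizers for $(r,\lambda_j)$. Lemmas~\ref{L7} and~\ref{L9} imply that $\mu_j\to0$. Hence $u_j\to0$ in $L_{1,loc}$, and therefore weakly in $\mathcal H$. Lemma~\ref{L8} provides a subsequence and a point $y$, $|y|\le r$, for which~\eqref{tail} holds with $\eps=r$.

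Fix a large $j$ in this subsequence, and put $\lambda=\lambda_j$ and $w(x)=u_j(x+y)$. Since $\mu_j$ is small,
$$
|u_j|\le r\Theta\ \mbox{ in }\Omega\setminus B_{2\rho},\qquad|w|\le r\Theta\ \mbox{ in }\Omega\setminus B_r.
$$
By the first inequality, the negative values of $u_j$ are not truncated. By the second, $w$ is not truncated at all. Consequently,
$$
V=\G(u_j)\le\int_\Omega|u_j|^\lambda u_j=\int_\Omega|w|^\lambda w=\G(w).
$$
As $\|w\|=1$, the function $w$ is also a maximizer. Equation~\eqref{EL} for $w$ reads $V\A w=|w|^\lambda$. Thus $u=V^{-1/(\lambda-1)}w$, regarded as a periodic function on $\R^n$, is a non-trivial continuous solution of $\A u=|u|^\lambda$. It is $O(|x'|^{1-s})$ as $|x'|\to\infty$, which completes the proof.
\end{proof}

\end{document}
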